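\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\eC}{\overline{\C}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\setm}{\setminus}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Exceptional sets of positive dimension in the\\
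maximum principle and the Iversen--Tsuji theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
We show that boundary sets of Hausdorff dimension less than one can be
ignored in the maximum principle for bounded holomorphic functions in an
arbitrary open subset of the plane. They can also be ignored in the
Iversen--Tsuji theorem on cluster sets of meromorphic functions, whose
classical form requires logarithmic capacity zero. Both results fail for
some sets of zero length. The main tool is a removability theorem, which is
proved by composing the function with a Hilbert space valued map that has
small distortion and vanishes outside a disc. This also gives a short proof of
Makarov's lower bound for the dimension of harmonic measure. For
$K$-quasiregular mappings we obtain the corresponding results for sets of
dimension less than $2/(K+1)$ in the plane and less than $c_n/K$ in $\R^n$.}

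\section{Introduction}

This paper is about the size of the boundary sets that can be disregarded
when a holomorphic function is estimated by its boundary values.
Let $G\subset\C$ be a nonempty open set, let $\bdy G$ be its boundary in the
Riemann sphere $\eC$, and let $E\varsubsetneq\bdy G$.
Suppose that $f$ is bounded and holomorphic in $G$ and that
\begin{equation}\label{eq-bdry}
 \limsup_{G\ni x\to\xi}|f(x)|\le M\quad\text{for every }\xi\in\bdy G\setm E.
\end{equation}
The classical extended maximum principle says that $|f|\le M$ in $G$ if $E$
has logarithmic capacity zero or, more generally, harmonic measure zero.

The local counterpart of this principle is expressed by cluster sets.
If $f$ is meromorphic in $G$ and $b\in\bdy G\setm\{\infty\}$, then the
\emph{cluster set} and the \emph{boundary cluster set modulo $E$} are
\begin{align*}
 \Cl(f,b)&=\bigcap_{r>0}\overline{f(G\cap B(b,r))},\\
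 \Cl_E(f,b)&=\bigcap_{r>0}
 \overline{\bigcup\{\Cl(f,\xi):\xi\in\bdy G\setm E,\ 0<|\xi-b|<r\}}.
\end{align*}
Clearly $\Cl_E(f,b)\subset\Cl(f,b)$. The Iversen--Tsuji theorem states that if
$b$ is an accumulation point of $\bdy G\setm E$ and $E$ has logarithmic
capacity zero, then
\begin{equation}\label{eq-IT}
 \bdy\Cl(f,b)\subset\Cl_E(f,b).
\end{equation}
It is due to Iversen~\cite{Iv} for $E=\varnothing$ and to Tsuji~\cite{Ts},
in 1943, for sets of capacity zero. It is one of the basic results on
cluster sets, see Collingwood--Lohwater~\cite{CL} and Noshiro~\cite{No}.

For subharmonic functions, capacity zero is the best condition that works in
all open sets. For holomorphic functions there is the problem of how much
larger $E$ can be. Two special cases suggest that the critical Hausdorff
dimension is one. If $G$ is the complement of a compact set $E$ with $\dim E<1$,
then the maximum principle holds by Painlev\'e's removability theorem.
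If $G$ is simply connected, then sets of dimension less than one have
harmonic measure zero, by Makarov~\cite{Ma}.
Neither argument covers a general $G$. The first one needs $f$ to be defined all
around $E$, and the second one fails because harmonic measure in an infinitely
connected domain can charge a set of dimension zero.
To our knowledge, it has been open whether any bound on $\dim E$,
even $\dim E=0$, suffices in all domains.
The following two theorems determine the critical dimension.
The set $E$ need not be closed or measurable.

\begin{thm}\label{thm-max}
\textup{(Maximum principle)}
Let $E\varsubsetneq\bdy G$ satisfy $\dim E<1$. If $f$ is a bounded holomorphic
function in $G$ for which \eqref{eq-bdry} holds, then $|f|\le M$ in $G$.
\end{thm}

\begin{thm}\label{thm-IT}
\textup{(Cluster sets)}
Let $E\subset\bdy G$ satisfy $\dim E<1$, let $b\ne\infty$ be an accumulation
point of $\bdy G\setm E$, and let $f$ be meromorphic in $G$.
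\begin{enumerate}
\item\label{IT-a}
The inclusion \eqref{eq-IT} holds. In particular, if $f$ is bounded, then
\begin{equation}\label{eq-limsup}
 \limsup_{G\ni x\to b}|f(x)|
 =\limsup_{\substack{\bdy G\setm E\ni\xi\to b\\ \xi\ne b}}\;
  \limsup_{G\ni x\to\xi}|f(x)|.
\end{equation}
\item\label{IT-b}
If $Y\subset\C$ is a compact subset of $\Cl(f,b)\setm\Cl_E(f,b)$ and $f$ omits
$Y$ in $G\cap B(b,r)$ for some $r>0$, then $Y$ has zero analytic capacity.
\end{enumerate}
\end{thm}

Both theorems fail for some compact sets of zero length, see
Example~\ref{ex-Lav}. Thus sets of zero $s$-dimensional Hausdorff measure can
always be ignored if and only if $s<1$.
We do not use Makarov's theorem, and its dimension bound is recovered in
Remark~\ref{rmk-Mak}. Another consequence is the following form of the
Iversen property.

\begin{cor}\label{cor-Iv}
Let $E\subset\C$ be compact with $\dim E<1$, and let $f$ be a nonconstant
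meromorphic function in $\eC\setm E$. If $V$ is an open disc and $U$ is a
component of $f^{-1}(V)$, then $f(U)$ is dense in $V$.
\end{cor}

The closest earlier result for general domains that we know of is due to
Kuroda~\cite{Ku}. He introduced the class $O^0_{AB}$ of Riemann surfaces, which
is defined by a maximum principle in all subregions, and proved the Iversen
property for this class. He also gave a sufficient condition, in terms of
systems of separating annuli, which applies to the complements of certain Cantor
sets of positive capacity. Theorem~\ref{thm-max} shows that
$\eC\setm E\in O^0_{AB}$ for every nonempty compact set $E$ with $\dim E<1$, see
Remark~\ref{rmk-Kur}.
For bounded functions, Gamelin~\cite{Ga} proved cluster set theorems in the
maximal ideal space of $H^\infty(G)$. One of them has an exceptional set of
values of zero analytic capacity, as in Theorem~\ref{thm-IT}\ref{IT-b}.
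Samokhin~\cite{Sa} characterized the domains in which bounded
holomorphic and bounded harmonic functions obey the same maximum principle.

Our method also applies to quasiregular mappings in $\R^n$, $n\ge2$,
see Section~\ref{sect-prel} for the definitions. Let
\[
 \delta(2,K)=\frac{2}{K+1}
 \quad\text{and}\quad
 \delta(n,K)=\frac{c_n}{K}\quad\text{for }n\ge3,
\]
where $c_n>0$ depends only on $n$ and is chosen in Section~\ref{sect-rem}.

\begin{thm}\label{thm-qr}
Theorem~\ref{thm-max} holds for $K$-quasiregular mappings, and
Theorem~\ref{thm-IT}\ref{IT-a} holds for $K$-quasimeromorphic mappings, in
every nonempty open set $G\subset\R^n$, if the condition $\dim E<1$ is replaced by
$\dim E<\delta(n,K)$.
\end{thm}

In space, the Iversen--Tsuji problem goes back to Martio--Rickman~\cite{MR}
and Vuorinen~\cite{Vu}, who considered exceptional sets of zero conformal
capacity. Such sets have dimension zero, so they are covered by
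Theorem~\ref{thm-qr} for all $K$. In the maximum principle, $2/(K+1)$ cannot be
increased, and for $n=3$ the bound must tend to $0$ as $K\to\infty$, see
Remark~\ref{rmk-qr-sharp}.

All these results are deduced from the following removability theorem.
Its point is that $f$ is only defined on one side of a level set, and that
this level set may accumulate at $E$ in an arbitrary way. We write
\[
 A=\{y\in\R^n:\tfrac12<|y|<1\}.
\]

\begin{thm}\label{thm-rem}
Let $\Om\subset\R^n$ be open, let $E\subset\Om$ be relatively closed with
$\dim E<\delta(n,K)$, and let $U\subset\Om\setm E$ be open. Assume that
$f:U\to A$ is $K$-quasiregular and that
\begin{equation}\label{eq-level}
 \lim_{U\ni x\to\xi}|f(x)|=1
\end{equation}
for every $\xi\in(\Om\cap\bdy U)\setm E$.
\begin{enumerate}
\item\label{rem-a}
If $\xi\in\Om\cap\bdy U$, then \eqref{eq-level} holds or there is $r>0$ such that
$B(\xi,r)\setm E\subset U$.
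\item\label{rem-b}
If $\Om=\R^n$ and $U$ is bounded, then $U$ is empty.
\end{enumerate}
\end{thm}

To prove it, we compose $f$ with a map $\Phi$ that has bounded distortion in $A$
and vanishes outside the unit ball. The composition can be extended by zero to
all of $\Om\setm E$, and then a theorem of Painlev\'e type applies.
A nonconstant quasiregular mapping cannot vanish on an open set, but maps into
spaces of higher dimension can. This was discovered by
Iwaniec--Verchota--Vogel~\cite{IVV}. A related example, with small distortion and
a zero of infinite order, is due to Rosay~\cite{Ro}.
Following Pankka~\cite{Pa}, such maps are called quasiregular curves.
To reach all dimensions below one we need the distortion of $\Phi$ to be
arbitrarily small, and we achieve this by an explicit map into $\ell^2$.

Removability of sets of small dimension for bounded quasiregular mappings is due
to Iwaniec--Martin~\cite{IM} and Iwaniec~\cite{Iw}, and the sharp planar bound
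to Astala~\cite{As}. For quasiregular curves in Euclidean spaces it was proved
by Ikonen~\cite{Ik}.

Section~\ref{sect-prel} contains notation and the standard facts that we need.
The maps $\Phi$ are constructed in Section~\ref{sect-Phi}, and
Theorem~\ref{thm-rem} is proved in Section~\ref{sect-rem}.
We deduce the maximum principle in Section~\ref{sect-max} and the cluster set
theorem in Section~\ref{sect-cl}. Sharpness is discussed in
Section~\ref{sect-sharp}. A reader interested only in the plane can skip
Lemmas~\ref{lem-Phi-n} and~\ref{lem-trunc} and Proposition~\ref{prop-space}.

\section{Quasiregular mappings and Sobolev spaces}\label{sect-prel}

\emph{From now on, $n\ge2$ and $K\ge1$, the sets $G$ and $\Om$ are open in
$\R^n$, and $\R^2$ is identified with $\C$.}

\medskip

Boundaries and closures are taken in $\R^n\cup\{\infty\}$, and $\dim E$ is the
Hausdorff dimension of $E\setm\{\infty\}$. The open unit ball is denoted by $\B$.
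The letter $C$ stands for constants that may change from line to line.

A continuous map $f\in W^{1,n}_{\rm loc}(G;\R^n)$ is \emph{$K$-quasiregular} if
$\|Df\|^n\le K\det Df$ a.e., where $\|\cdot\|$ is the operator norm.
A continuous map $f:G\to\R^n\cup\{\infty\}$ is \emph{$K$-quasimeromorphic} if,
for every sense-preserving M\"obius transformation $T$, the map $T\circ f$ is
$K$-quasiregular in the set where it is finite.
Sense-preserving M\"obius changes of variables do not affect $K$.
For $n=2$ and $K=1$ we get the holomorphic and meromorphic functions, and
$\delta(2,1)=1$. See Rickman~\cite{Ri} for the general theory.

We will use maps $F=(F_j)$ with values in $(\R^n)^m$ or, when $n=2$, in the
complex sequence space $\ell^2$. Here $|F|^2=\sum_j|F_j|^2$ and
$|DF|^2=\sum_j|DF_j|^2$, with the Euclidean norm on matrices.
We write $F\in W^{1,q}$ if all $F_j\in W^{1,q}$ and $|F|,|DF|\in L^q$, and
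similarly for $W^{1,q}_{\rm loc}$.
If $F\in W^{1,3}(\C;\ell^2)$, then $F$ has a H\"older continuous representative.
This follows by applying Morrey's inequality to $\langle F,e\rangle$ for
finitely supported unit vectors $e$. For $F$ with values in $(\R^n)^m$ we put
\[
 J(F)=\sum_{j=1}^m\det DF_j.
\]
Then $\int J(F)\,dx=0$ whenever $F\in W^{1,n}(\R^n)$ has compact support.

The \emph{Beurling transform} $S$ is bounded on $L^q(\C)$ for $1<q<\infty$, and
$\partial g=S\dbar g$ for compactly supported $g\in W^{1,q}(\C)$, see
Astala--Iwaniec--Martin~\cite[Chapter~4]{AIM}.
By the Marcinkiewicz--Zygmund theorem \cite[Theorem~5.5.1]{Gr}, every bounded
linear operator on $L^q$ is also bounded when it acts componentwise on
$L^q(\C;\ell^2)$. We denote the norm of $S$ on this space by $S_q$.

The assumption on the dimension is used through the following well-known lemma.

\begin{lem}\label{lem-cutoff}
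Let $1<p<n$ and let $E\subset\R^n$ be compact with $\dim E<n-p$. Then there are
Lipschitz functions $\zeta_j:\R^n\to[0,1]$, each vanishing near $E$, such that
$\zeta_j\to1$ a.e.\ and $\|\nabla\zeta_j\|_{p}\to0$.
\end{lem}

\begin{proof}
Cover $E$ by finitely many balls $B(x_i,r_i)$ with $x_i\in E$, $r_i<1/j$ and
$\sum_ir_i^{n-p}<1/j$. Let $\zeta_j$ be the minimum of $1$ and the functions
$(|x-x_i|/r_i-1)_+$. Then $\int|\nabla\zeta_j|^p\,dx\le C/j$, and
$\zeta_j(x)=1$ if $\dist(x,E)\ge2/j$.
\end{proof}

\section{Maps of bounded distortion vanishing outside a ball}\label{sect-Phi}

The planar map is built from the reproducing kernel of a weighted Bergman space.

\begin{lem}\label{lem-Phi-2}
For every $k>0$ there is a bounded Lipschitz map $\Phi:\C\to\ell^2$, with
$C^1$ components and $|D\Phi|$ bounded, such that $\Phi(w)=0$ if and only if
$|w|\ge1$, and
\[
 |\dbar\Phi(w)|\le k|\partial\Phi(w)|\quad\text{if }|w|\ge\tfrac12.
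\]
\end{lem}

\begin{proof}
Choose an integer $a\ge\max\{2,4/k^2\}$ and let
\[
 \Phi_j(w)=\binom{a+j-1}{j}^{1/2}(1-|w|^2)_+^a\,\bar w^j,\quad j=0,1,\dots.
\]
These functions are $C^1$, and they vanish together with their first derivatives
when $|w|\ge1$. Let $0<t=|w|^2<1$. Then $|\Phi_j(w)|^2=(1-t)^a\pi_j$, where
\[
 \pi_j=\binom{a+j-1}{j}t^j(1-t)^a.
\]
The binomial series for $(1-t)^{-a}$ and its first two derivatives give
\[
 \sum_{j=0}^\infty\pi_j=1,\qquad
 \sum_{j=0}^\infty j\pi_j=\frac{at}{1-t}=:\sigma,\qquad
 \sum_{j=0}^\infty(j-\sigma)^2\pi_j=\frac{at}{(1-t)^2}.
\]
Differentiating $\Phi_j$, we find that $w\,\partial\Phi_j=-\sigma\Phi_j$ and
$\bar w\,\dbar\Phi_j=(j-\sigma)\Phi_j$. Hence
\[
 |\Phi|^2=(1-t)^a,\qquad
 |\partial\Phi|^2=a^2t(1-t)^{a-2},\qquad
 |\dbar\Phi|^2=a(1-t)^{a-2}.
\]
These identities also hold at $w=0$. So $|\Phi|$ and $|D\Phi|$ are bounded, and
thus $\Phi$ is Lipschitz. For $\tfrac14\le t<1$ we have
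$|\dbar\Phi|^2/|\partial\Phi|^2=1/(at)\le k^2$.
\end{proof}

In space we only need some bound for the distortion. We obtain it by writing a
divergence as a sum of Jacobians.

\begin{lem}\label{lem-Phi-n}
There are $m$ and $L\ge1$, depending only on $n$, and a bounded Lipschitz map
$\Phi:\R^n\to(\R^n)^m$ which is smooth in $\B$, vanishes outside $\B$ and satisfies
\[
 \Phi\ne0\quad\text{and}\quad|D\Phi|^n\le LJ(\Phi)\qquad\text{in }A.
\]
\end{lem}

\begin{proof}
Let $d(y)=1-|y|$. Fix a smooth vector field $X$ on $\R^n$ such that
$X(y)=(1-|y|^{-n})y$ for $|y|\ge\tfrac12$. Then $|X|\le Cd$ in $\B$, while
$X\ne0$ and $\Div X=n$ in $A$.

Take a Whitney cover of $\B$ by balls $B_\nu=B(y_\nu,r_\nu)$, $\nu=1,2,\dots$,
with $r_\nu=d(y_\nu)/10$ and with the balls $\tfrac15B_\nu$ pairwise disjoint.
Each $3B_\nu$ meets at most $N=N(n)$ of the balls $3B_{\nu'}$, itself included,
and these have comparable radii. There are therefore functions
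$\varphi_\nu\in C_c^\infty(2B_\nu)$ and $\chi_\nu\in C_c^\infty(3B_\nu)$, with
values in $[0,1]$, such that
\[
 \sum_\nu\varphi_\nu=1\text{ in }\B,\qquad\chi_\nu=1\text{ in }2B_\nu,\qquad
 |\nabla\varphi_\nu|+|\nabla\chi_\nu|\le\frac{C}{r_\nu}.
\]
For $1\le i\le n$, let $\Psi_{\nu,i}:\R^n\to\R^n$ be the map whose $i$th
coordinate is $\varphi_\nu X_i$ and whose $l$th coordinate, for $l\ne i$, is
$\chi_\nu(y)(y-y_\nu)_l$. Then
\[
 |\Psi_{\nu,i}|\le Cr_\nu,\qquad|D\Psi_{\nu,i}|\le C,\qquad
 \det D\Psi_{\nu,i}=\partial_i(\varphi_\nu X_i).
\]
For the last identity, note that in $2B_\nu$ the $l$th row of $D\Psi_{\nu,i}$ is
the $l$th unit vector when $l\ne i$, while outside $2B_\nu$ the $i$th row is zero.

Split the indices into $N$ classes $I_1,\dots,I_N$ so that the balls
$3B_\nu$ within each class are pairwise disjoint. Let $\Phi$ have the $m=nN$
components
\[
 \Phi_{s,i}=\sum_{\nu\in I_s}\Psi_{\nu,i},\quad 1\le s\le N,\ 1\le i\le n.
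\]
These sums are locally finite in $\B$, and $|\Phi|\le Cd$ and $|D\Phi|\le C$ there.
Since $\Phi=0$ outside $\B$, it is Lipschitz on $\R^n$. In $A$ we have
\[
 J(\Phi)=\sum_{\nu,i}\partial_i(\varphi_\nu X_i)=\Div X=n,
\]
which gives the required inequality. Finally, the $i$th coordinate of
$\sum_s\Phi_{s,i}$ is $X_i$, and so $\Phi\ne0$ in $A$.
\end{proof}

\section{Removable singularities}\label{sect-rem}

\emph{In this section, $E$ is a relatively closed subset of $\Om$.}

\medskip

We first prove two results of Painlev\'e type. The planar one is the usual
Neumann series argument for the Beltrami equation, cf.\ \cite[Chapter~5]{AIM},
with an operator valued coefficient.

\begin{prop}\label{prop-plane}
Let $n=2$, $1<p<2$, $\dim E<2-p$ and $0<k<1/\max\{S_p,S_3\}$. Assume that
$F\in W^{1,2}_{\rm loc}(\Om\setm E;\ell^2)$ is bounded and continuous and that
$|\dbar F|\le k|\partial F|$ a.e. Then $F$ has a continuous extension to $\Om$.
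If $\Om=\C$ and $F$ has bounded support, then $F\equiv0$.
\end{prop}

\begin{proof}
For a.e.\ $z$, define a complex linear operator $\mu(z)$ on $\ell^2$ by
\[
 \mu(z)v=\frac{\langle v,\partial F(z)\rangle}{|\partial F(z)|^2}\,\dbar F(z)
 \quad\text{if }z\in\Om\setm E\text{ and }\partial F(z)\ne0,
\]
and by $\mu(z)=0$ otherwise. Then $\|\mu(z)\|\le k$ and $\dbar F=\mu\,\partial F$
a.e.\ in $\Om$. The series $R=\sum_{i=0}^\infty(\mu S)^i$ converges in operator norm
on both $L^p(\C;\ell^2)$ and $L^3(\C;\ell^2)$, and it inverts $I-\mu S$.

Let $\eta\in C_c^\infty(\Om)$, let $\zeta_j$ be given by Lemma~\ref{lem-cutoff}
for $E\cap\supp\eta$, and put $\eta_j=\eta\zeta_j$. Since $\eta_j$ has compact
support in $\Om\setm E$, the map $g_j=\eta_jF$ belongs to $W^{1,2}(\C;\ell^2)$, and
\[
 (I-\mu S)\dbar g_j=\dbar g_j-\mu\,\partial g_j
 =(\dbar\eta_j)F-(\partial\eta_j)\mu F=:\psi_j.
\]
As $F$ is bounded and $\nabla\eta_j\to\nabla\eta$ in $L^p$, we see that
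\[
 \psi_j\to\psi:=(\dbar\eta)F-(\partial\eta)\mu F\quad\text{in }L^p(\C;\ell^2).
\]
Thus $g_j\to\eta F$, $\dbar g_j\to R\psi$ and $\partial g_j\to SR\psi$ in
$L^p(\C;\ell^2)$. So $R\psi$ and $SR\psi$ are the weak derivatives of
$\eta F$ in $\C$. They belong to $L^3(\C;\ell^2)$, because $\psi$ is bounded and
has compact support. Hence $F\in W^{1,3}_{\rm loc}(\Om;\ell^2)$, and the
continuous representative of $F$ is the required extension.

If $\Om=\C$ and $F$ has bounded support, then
$\|\partial F\|_3\le S_3\|\dbar F\|_3\le kS_3\|\partial F\|_3<\infty$.
It follows that $DF=0$ a.e., and so $F\equiv0$.
\end{proof}

The result that we need in space, Proposition~\ref{prop-space}, is contained
in Ikonen's theorem~\cite{Ik}. To keep the paper self-contained we prove it
by Lipschitz truncation, following Lewis~\cite{Le} and Faraco--Zhong~\cite{FZ}.

\begin{lem}\label{lem-trunc}
There is $\kappa=\kappa(n,m)\in(0,\tfrac12]$ with the following property.
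Let $\La\ge1$ and $p=n-\kappa/\La$. Assume that $g\in W^{1,p}(\R^n;(\R^n)^m)$ and
$0\le\psi\in L^\infty(\R^n)$ have compact support and that
\begin{equation}\label{eq-pert}
 |Dg|^n\le2\La J(g)+\psi^n\quad\text{a.e.}
\end{equation}
Then $\|Dg\|_q\le C\|\psi\|_q$ for $q=p$ and for $q=n$.
\end{lem}

\begin{proof}
All constants in this proof depend only on $n$ and $m$.
Let $\eps=n-p$, $h=|Dg|+\psi$ and $H=\M h$, where $\M$ is the Hardy--Littlewood
maximal operator. Then $h\le H$ and $h^n\le2^n(\La J(g)+\psi^n)$ a.e.

Outside a null set, $|g(x)-g(y)|\le C|x-y|(H(x)+H(y))$, see
Haj\l asz~\cite{Ha}. So for each $t>0$ there is a $Ct$-Lipschitz map $g_t$ on
$\R^n$ such that $g_t=g$ and $Dg_t=Dg$ a.e.\ in $\{H\le t\}$.
The set $\{H>t\}$ is bounded. Hence $g_t$ has compact support and
$\int J(g_t)\,dx=0$, which gives
\[
 \int_{\{H\le t\}}h^n\,dx\le C\La t^n|\{H>t\}|+2^n\int_{\{H\le t\}}\psi^n\,dx.
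\]
Let $s>0$ and $H_s=\max\{H,s\}$. Multiplying by $\eps t^{-\eps-1}$ and
integrating over $t>s$, we obtain
\begin{equation}\label{eq-I}
 I(s):=\int h^nH_s^{-\eps}\,dx
 \le C\kappa\int_{\{H>s\}}H^p\,dx+2^n\int\psi^nH_s^{-\eps}\,dx.
\end{equation}
Note that $I(s)\le\int h^p\,dx<\infty$.

Let $Z=\{h>s/2\}$. Since $H\le\M(h\chi_Z)+s/2$, we have $H_s\le2\M(h\chi_Z)$
a.e.\ in $Z\cup\{H>s\}$. As $\tfrac32\le p\le n$, the maximal theorem shows that
\begin{equation}\label{eq-HL}
 \int_{Z\cup\{H>s\}}H_s^p\,dx\le C\int_Zh^p\,dx.
\end{equation}
By H\"older's inequality,
\[
 \int_Zh^p\,dx\le I(s)^{p/n}\biggl(\int_ZH_s^p\,dx\biggr)^{\eps/n}.
\]
Together with \eqref{eq-HL}, this yields
\begin{equation}\label{eq-back}
 \int_Zh^p\,dx\le CI(s)\quad\text{and}\quad\int_{\{H>s\}}H^p\,dx\le CI(s).
\end{equation}
If $\kappa$ is small enough, the first term on the right in \eqref{eq-I} is
therefore at most $\tfrac12I(s)$, and so
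\[
 I(s)\le2^{n+1}\int\psi^nH_s^{-\eps}\,dx.
\]
Since $\psi\le H_s$ a.e., we get $I(s)\le2^{n+1}\int\psi^p\,dx$. The case $q=p$ now
follows from \eqref{eq-back} by letting $s\to0$. Since $s\le H_s$, we also get
\[
 \int_{\{H\le s\}}h^n\,dx\le s^\eps I(s)\le2^{n+1}\int\psi^n\,dx,
\]
and the case $q=n$ follows by letting $s\to\infty$.
\end{proof}

\begin{prop}\label{prop-space}
Let $\La\ge1$ and $\dim E<\kappa/\La$. Assume that
$F\in W^{1,n}_{\rm loc}(\Om\setm E;(\R^n)^m)$ is bounded and continuous and that
$|DF|^n\le\La J(F)$ a.e. Then $F$ has a continuous extension to $\Om$.
If $\Om=\R^n$ and $F$ has bounded support, then $F\equiv0$.
\end{prop}

\begin{proof}
Here the constants may also depend on $\La$. Let $\eta\ge0$ be Lipschitz,
let $c$ be a constant vector and put $g=\eta(F-c)$. Then $Dg=\eta DF+Q$, where
$|Q|=|F-c|\,|\nabla\eta|$. As a function of the matrix $Dg$, the expression
$|Dg|^n-\La J(g)$ is $C^1$ and homogeneous of degree $n$, and it is nonpositive at
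$\eta DF$. The mean value theorem and Young's inequality therefore give
\[
 |Dg|^n-\La J(g)\le C(|Dg|+|Q|)^{n-1}|Q|\le\tfrac12|Dg|^n+C|Q|^n.
\]
Thus \eqref{eq-pert} holds with $\psi=C|F-c|\,|\nabla\eta|$.

Let $p=n-\kappa/\La$ and $0\le\eta\in C_c^\infty(\Om)$, and let $\zeta_j$ be given
by Lemma~\ref{lem-cutoff} for $E\cap\supp\eta$. By Lemma~\ref{lem-trunc} with
$q=p$, the maps $\eta\zeta_jF$ are bounded in $W^{1,p}(\R^n)$. They converge to
$\eta F$ in $L^p$, and so $F\in W^{1,p}_{\rm loc}(\Om)$. Since $E$ has measure
zero, we can now apply Lemma~\ref{lem-trunc} to $\eta(F-c)$ itself, with $q=n$:
\begin{equation}\label{eq-Cacc}
 \int|D(\eta(F-c))|^n\,dx\le C\int|F-c|^n|\nabla\eta|^n\,dx.
\end{equation}
In particular, $F\in W^{1,n}_{\rm loc}(\Om)$.

Let $B$ be a ball with $\overline{2B}\subset\Om$. Take $\eta$ to be a standard
cutoff function for $B$ in $2B$, and $c$ to be the mean of $F$ over $2B\setm B$.
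By \eqref{eq-Cacc} and the Poincar\'e inequality in the annulus,
\[
 \int_B|DF|^n\,dx\le C\int_{2B\setm B}|DF|^n\,dx,
 \quad\text{i.e.}\quad
 \int_B|DF|^n\,dx\le\frac{C}{C+1}\int_{2B}|DF|^n\,dx.
\]
Iteration and Morrey's Dirichlet growth theorem show that $F$ has a locally
H\"older continuous representative in $\Om$.
The last assertion follows from \eqref{eq-Cacc} with $c=0$ and with $\eta=1$
near the support of $F$.
\end{proof}

We now fix $c_n=\kappa(n,m)/L$, where $m$ and $L$ are as in
Lemma~\ref{lem-Phi-n}.

\begin{proof}[Proof of Theorem~\ref{thm-rem}]
If $n=2$, we first reduce to the case $K=1$. By the measurable Riemann mapping
theorem and Sto\"\i low factorization \cite[Chapter~5]{AIM}, there is a
$K$-quasiconformal homeomorphism $\phi$ of $\C$ such that $f\circ\phi^{-1}$ is
holomorphic in $\phi(U)$. Astala's distortion theorem~\cite{As} states that
\[
 \dim\phi(E)\le\frac{2K\dim E}{2+(K-1)\dim E}
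\]
for compact $E$, and hence this holds for our $\sigma$-compact set. The right-hand
side is less than $1$, since $\dim E<2/(K+1)$. The remaining assumptions and the
conclusions are invariant under $\phi$. For $n=2$ we may thus assume that $f$ is
holomorphic and $\dim E<1$.

In that case, choose $p$ and $k$ as in Proposition~\ref{prop-plane} and let $\Phi$
be given by Lemma~\ref{lem-Phi-2}. For $n\ge3$, let $\Phi$ be given by
Lemma~\ref{lem-Phi-n}. Fix $\tfrac12<t<1$, put $f_t=f/t$ and define
\[
 F=\begin{cases}
   \Phi\circ f_t&\text{in }U,\\
   0&\text{in }\Om\setm(U\cup E).
 \end{cases}
\]
By \eqref{eq-level}, $F$ vanishes in a neighbourhood of each point of
$\Om\setm(U\cup E)$. Hence $F$ is bounded and continuous, and it belongs to
$W^{1,n}_{\rm loc}(\Om\setm E)$. Outside the open set $U_t=\{x\in U:|f(x)|<t\}$
we have $F=0$, and thus $DF=0$ a.e. In $U_t$, the values of $f_t$ lie in $A$.
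For $n=2$, the chain rule therefore gives
\[
 |\dbar F|=|(\dbar\Phi)\circ f_t|\,|f_t'|
 \le k|(\partial\Phi)\circ f_t|\,|f_t'|=k|\partial F|\quad\text{in }U_t.
\]
For $n\ge3$ it gives
\[
 |DF|^n\le|(D\Phi)\circ f_t|^n\|Df_t\|^n
 \le LK(J(\Phi)\circ f_t)\det Df_t=LKJ(F)\quad\text{a.e.\ in }U_t.
\]
So Proposition~\ref{prop-plane}, or Proposition~\ref{prop-space} with $\La=LK$,
applies to $F$. In particular, $F$ extends continuously to $\Om$.

\ref{rem-a}
Assume that $B(\xi,r)\setm E\not\subset U$ for every $r>0$. Then $\xi$ lies in the
closure of $\Om\setm(U\cup E)$, and so $F(\xi)=0$. Suppose that
$\liminf_{U\ni x\to\xi}|f(x)|<t$. Then there are $x_j\in U$ such that $x_j\to\xi$
and $f_t(x_j)\to y$, where $1/(2t)\le|y|<1$. Thus $y\in A$ and $\Phi(y)=F(\xi)=0$,
which is impossible. Letting $t\to1$ proves \eqref{eq-level}.

\ref{rem-b}
Now $F$ has bounded support, and so $F\equiv0$. As $\Phi\ne0$ in $A$, this means
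that $U_t$ is empty. Since $U$ is the union of the sets $U_t$, it is also empty.
\end{proof}

\section{The maximum principle}\label{sect-max}

\begin{proof}[Proof of Theorem~\ref{thm-max} and the first part of Theorem~\ref{thm-qr}]
Let $f$ be bounded and $K$-quasiregular in $G$, and let $\dim E<\delta(n,K)$.
After a M\"obius change of variables we may assume that $\infty\in\bdy G\setm E$.
Suppose that $M_0:=\sup_G|f|>M$. Choose $\lambda$ with
$\max\{M,\tfrac12M_0\}<\lambda<M_0$ and let
\[
 U=\{x\in G:|f(x)|>\lambda\}\quad\text{and}\quad E_0=\bdy U\cap\bdy G.
\]
Then $U$ is open and nonempty. By \eqref{eq-bdry}, $U$ is bounded and $E_0$ is a
compact subset of $E$. The set $\bdy U\setm E_0$ lies in $G$, and $|f|=\lambda$ there.

Let $T$ be a sense-preserving M\"obius transformation with $|T(y)|=\lambda/|y|$.
Then $T\circ f$ is a $K$-quasiregular map of $U$ into $A$, and its modulus tends
to $1$ at each point of $\bdy U\setm E_0$. This contradicts
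Theorem~\ref{thm-rem}\ref{rem-b}, applied with the set $E_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-Iv}]
Suppose that $f(U)$ is not dense in $V$. After composing $f$ with a M\"obius
transformation, we may assume that $V=\B$ and that $f(U)$ omits a neighbourhood
of~$0$. Then $1/f$ is bounded and holomorphic in $U$, with $|1/f|>1$ in $U$ and
$|1/f|=1$ on $\bdy U\setm E$. If $\bdy U\not\subset E$, this contradicts
Theorem~\ref{thm-max}, after a point of $\bdy U$ has been moved to $\infty$.
If $\bdy U\subset E$, then $U=\eC\setm E$, since a compact set of zero length does
not separate the sphere. In this case $f$ is bounded, and hence constant by
Painlev\'e's theorem, which is again a contradiction.
\end{proof}

\begin{remark}\label{rmk-Mak}
Let $G\varsubsetneq\C$ be a simply connected domain, let
$E\subset\C\cap\bdy G$ be compact with $\dim E<1$, and let $u$ be the harmonic
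measure of $E$ in $G$. All boundary points of $G$ are regular, so $u$ tends to $0$ at
every point of $\bdy G\setm E$. If $\tilde u$ is a harmonic conjugate of $u$, then
Theorem~\ref{thm-max} applied to $e^{u+i\tilde u}$ shows that $u\equiv0$.
By inner regularity, harmonic measure vanishes on all Borel sets of dimension
less than one. This is Makarov's lower bound for the dimension.
We do not recover his finer result with the iterated logarithm, and we do not know
whether the gauge function in \cite{Ma} suffices in Theorem~\ref{thm-max}.
\end{remark}

\begin{remark}\label{rmk-Kur}
An open Riemann surface is in Kuroda's class $O^0_{AB}$ if no subregion $U$
with nonempty analytic relative boundary carries a nonconstant bounded holomorphic
function $f$ whose real part tends to $0$ on that boundary.
Let the surface be $\eC\setm E$, where $E\ne\varnothing$ is compact and $\dim E<1$.
Theorem~\ref{thm-max}, applied to $e^{f}$ and $e^{-f}$ in $U$, gives
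$\operatorname{Re}f\equiv0$. Hence $\eC\setm E\in O^0_{AB}$.
\end{remark}

\section{Cluster sets}\label{sect-cl}

\begin{proof}[Proof of Theorem~\ref{thm-IT}\ref{IT-a} and the second part of Theorem~\ref{thm-qr}]
Let $f$ be $K$-quasimeromorphic in $G$, and let $\dim E<\delta(n,K)$.
We may assume that $b\in E$. Suppose that there is a point
$a\in\bdy\Cl(f,b)\setm\Cl_E(f,b)$. After composing $f$ with a M\"obius
transformation, we may assume that $a\ne\infty$.

Choose $\rho>0$ such that $B(a,3\rho)$ does not meet $\Cl_E(f,b)$, and choose
$y\in B(a,\rho)\setm\Cl(f,b)$. Then $0<d:=\dist(y,\Cl(f,b))<\rho$, and so the
closure of $B(y,\tfrac32d)$ lies in $B(a,3\rho)$. Replacing $f$ by
$2(f-y)/(3d)$, we arrive at
\[
 \Cl_E(f,b)\cap\overline\B=\varnothing
 \quad\text{and}\quad\liminf_{G\ni x\to b}|f(x)|=\tfrac23.
\]
By compactness, there is a ball $\Om$ centred at $b$ such that $|f|>\tfrac12$ in
$G\cap\Om$ and
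\begin{equation}\label{eq-away}
 \Cl(f,\xi)\cap\overline\B=\varnothing
 \quad\text{for every }\xi\in(\Om\cap\bdy G)\setm E.
\end{equation}
Let
\[
 U=\{x\in G\cap\Om:|f(x)|<1\}\quad\text{and}\quad E_0=\Om\cap\bdy U\cap\bdy G.
\]
Then $f(U)\subset A$. The set $E_0$ is relatively closed in $\Om$, and
$E_0\subset E$ by \eqref{eq-away}. Moreover, $(\Om\cap\bdy U)\setm E_0$ lies in $G$,
and $|f|=1$ there. Thus Theorem~\ref{thm-rem} applies with the set $E_0$.

We have $b\in\bdy U$ and $\liminf_{U\ni x\to b}|f(x)|=\tfrac23$.
By Theorem~\ref{thm-rem}\ref{rem-a}, there is therefore $r>0$ such that
$B(b,r)\setm E_0\subset U\subset G$. This is impossible, since $B(b,r)$ contains a
point of $\bdy G\setm E$. Hence \eqref{eq-IT} holds.

If $f$ is bounded, then the two sides of \eqref{eq-limsup} are the maxima of
$|y|$ over $\Cl(f,b)$ and over $\Cl_E(f,b)$, respectively. The first maximum is
attained on $\bdy\Cl(f,b)$, so they are equal.
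\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-IT}\ref{IT-b}]
By \eqref{eq-IT}, the set $D=\Cl(f,b)\setm\Cl_E(f,b)$ is open.
Suppose that $Y$ has positive analytic capacity. Then there is a nonconstant
holomorphic function $g$, with $\sup|g|=1$, in the component $W$ of $\eC\setm Y$
that contains $\infty$. Let $g=0$ in the other components, so that $|g|<1$ in
$\eC\setm Y$. The function $h=g\circ f$ is bounded and holomorphic in $G\cap B(b,r)$.

Let $V$ be a compact neighbourhood of $\Cl_E(f,b)$ that does not meet $Y$, and let
$\theta=\max_V|g|<1$. If $\xi\in\bdy G\setm E$ is sufficiently close to $b$ and
$\xi\ne b$, then $\Cl(f,\xi)$ lies in the interior of $V$. Hence
$\limsup_{x\to\xi}|h(x)|\le\theta$ for such $\xi$. Applying \eqref{eq-limsup} to
$h$ in $G\cap B(b,r)$, we get $\limsup_{x\to b}|h(x)|\le\theta$.

On the other hand, there are $w_j\in W$ with $|g(w_j)|\to1$. They can only
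accumulate on $Y$, so $w_j\in D\subset\Cl(f,b)$ for large $j$.
Then $g(w_j)\in\Cl(h,b)$, and thus $|g(w_j)|\le\theta$, a contradiction.
\end{proof}

\section{Sharpness}\label{sect-sharp}

\begin{example}\label{ex-Lav}
By Lavrentiev~\cite{La}, see also McMillan--Piranian~\cite{MP}, there is a bounded
Jordan domain $G$ whose boundary contains a set of zero length and positive
harmonic measure. Let $E$ be a compact subset of it whose harmonic measure $u$ is
positive, and let $f=e^{u+i\tilde u}$. Then $1<|f|<e$ in $G$, while $|f|$ tends to
$1$ at every point of $\bdy G\setm E$. So the maximum principle fails for $E$.

There is also a point $b\in\bdy G$ with $\limsup_{x\to b}|f(x)|>1$. It is an
accumulation point of $\bdy G\setm E$, since $E$ contains no arc.
Hence \eqref{eq-limsup} and \eqref{eq-IT} fail as well.
\end{example}

In Tsuji's theorem, the omitted values form a set of logarithmic capacity zero.
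The next example shows that this does not remain true in
Theorem~\ref{thm-IT}\ref{IT-b}.

\begin{example}
Let $f(z)=e^{-i/z}$ in the upper half-plane $P$. Take a compact set
$Y\subset\B\setm\{0\}$ of positive logarithmic capacity with $\dim Y<1$, and let
$E=f^{-1}(Y)$ and $G=P\setm E$. Then $\dim E<1$. For the restriction of $f$ to $G$
we have $\Cl(f,0)=\overline\B$ and $\Cl_E(f,0)=\bdy\B$, and it omits $Y$.
\end{example}

\begin{remark}\label{rmk-qr-sharp}
Let $E\subset\R^n$ be compact with empty interior, and let $f$ be a nonconstant
bounded $K$-quasiregular mapping in $G=\R^n\setm E$. Isolated singularities of
bounded quasiregular mappings are removable, so $f$ has a limit $y$ at $\infty$.
Since $\bdy G\setm E=\{\infty\}$, the maximum principle fails for $f-y$, with $M=0$.

For $n=2$ and each $K$, Astala~\cite{As} constructed such examples with $\dim E$
arbitrarily close to $2/(K+1)$. Thus $\delta(2,K)$ cannot be increased in the
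maximum principle. For $n=3$, Rickman~\cite{Ri95} constructed such examples with
$\dim E$ arbitrarily small and $K$ large. Hence $\delta(3,K)$ cannot be replaced by
a positive number independent of $K$. We do not know the optimal bound when $n\ge3$.
\end{remark}

\end{document}
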